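# Speed and Gaussian fluctuations of the Kesten–Sidoravicius infection front for arbitrary diffusion rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reaction $I+S\to 2I$ among random walks started from a Poisson configuration, where infected and susceptible particles jump at arbitrary positive rates. For unequal rates the process is neither monotone nor subadditive, and only linear upper and lower bounds on its growth were known, even on $\mathbb Z$. We prove the one-dimensional shape theorem, a functional central limit theorem for the front with positive variance, and convergence of the configuration seen from the front. The results hold at every density, for finite or infinite reaction rate, on $\mathbb Z$ and on every cylinder.

## 1. Introduction

### Model and result

Let $\Gamma$ be a finite connected graph with a distinguished vertex $o$. Particles move on the Cartesian product $\mathbb Z\times\Gamma$, and the $\mathbb Z$-coordinate is called the *level*. A one-vertex $\Gamma$ gives $\mathbb Z$. A discrete torus gives a cylinder of any dimension and width.

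A susceptible particle crosses each incident edge at rate $D_S$, and an infected particle at rate $D_I$. A susceptible particle sharing a vertex with $n\ge1$ infected particles becomes infected at rate $\lambda n$, or immediately if $\lambda=\infty$. Initially each vertex carries an independent Poisson($\rho$) number of susceptible particles, and one infected particle is added at $(0,o)$.

Let $r_t$ be the highest level of an infected particle at time $t$. Put $R_t=\max_{s\le t}r_s$ and $T_x=\inf\{t:r_t\ge x\}$.

**Theorem.** *For every $\Gamma$, all $\rho,D_S,D_I\in(0,\infty)$ and all $\lambda\in(0,\infty]$, there are constants $v,\sigma\in(0,\infty)$ with the following properties.*

1. *(Shape theorem.) Almost surely $r_t/t\to v$. For every $\eta>0$ and all large $t$, all particles with $|\text{level}|\le(v-\eta)t$ are infected, and none with $|\text{level}|\ge(v+\eta)t$ is.*
2. *(Central limit theorem.) The process $n^{-1/2}(r_{nt}-vnt)$, $t\ge0$, converges in law in Skorokhod space to Brownian motion with variance $\sigma^2$.*
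3. *(Equilibrium at the front.) Let $\zeta_t$ record the number of particles of each type at each vertex, with levels measured from $r_t$. There is a probability measure $\nu$ such that, for every $m$, the law of $\zeta_t$ on the levels $\ge-m$ converges in total variation to the corresponding marginal of $\nu$.*
4. *(Renewal structure.) There are random levels $\kappa_1<\kappa_2<\cdots$ such that the pairs $(\kappa_{k+1}-\kappa_k,\,T_{\kappa_{k+1}}-T_{\kappa_k})$ are i.i.d., and $\mathbb P(\kappa_2+T_{\kappa_2}>m)\le Ce^{-m^c}$ for some $c,C>0$.*

### Previous results

Comets, Quastel and Ramírez [4] introduced regeneration times for reaction fronts in order to treat models without subadditivity. They proved a law of large numbers and a central limit theorem for a combustion model with immobile fuel and a cap on the number of particles per site. They removed the cap in [5], which treats the case $D_S=0$.

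When both species move and $\lambda=\infty$, the best results known to us are these.

* Kesten and Sidoravicius [7] proved a linear upper bound for all rates. For $D_I=D_S$ they proved a linear lower bound [7] and a shape theorem on $\mathbb Z^d$ [8].
* Bérard and Ramírez [2] proved the central limit theorem on $\mathbb Z$ for $D_I=D_S$. For $D_I>D_S$ they treated a modified model in which visited sites remain infectious forever. They left the original model with unequal rates open, and noted that their results say nothing about $D_I<D_S$.
* Dauvergne and Sly [6] proved a linear lower bound for all positive rates, in all dimensions. They point out that the monotonicity behind the shape theorem of [8] is unavailable when $D_I\ne D_S$.

Birkner, Callegaro and Černý [3] recently proved a one-dimensional shape theorem for a class of non-monotone systems. Their hypotheses require the dynamics to forget the initial state locally, which a system with conserved particle number does not do.

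For $D_I\ne D_S$, all four parts of the theorem are, to our knowledge, new even on $\mathbb Z$ with $\lambda=\infty$. We also know of no earlier central limit theorem for this model with finite $\lambda$ or on cylinders. We do not address the shape theorem on $\mathbb Z^d$ for $d\ge2$.

### Method

A slow front depletes the region ahead of it, which can slow it further. We break this feedback as follows. A front that crosses $m$ levels at diffusive speed infects a positive power of $m$ particles, and the fastest of these beats diffusion by a factor of order $\sqrt{\log m}$. We apply this observation at the *largest* scale on which the front has recently been slow. At that scale, maximality itself excludes depletion. This gives stretched exponential estimates conditional on an arbitrary past, without renormalization or monotonicity (Section 3).

Section 4 controls the susceptible particles that slip behind the front. Sections 5 and 6 construct the renewals.

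Two ideas come from earlier work. Unexplored trajectories remain Poisson, as in [2, 6, 10]. Renewals separate old from new particles both forwards and backwards in time, as in [2], which builds on [4, 5].

## 2. Construction and basic tools

Constants $c,C>0$ depend only on the parameters of the model. We write $\varepsilon(m)$ for any deterministic quantity bounded by $C\exp(-m^c)$. Such bounds survive multiplication by polynomials, replacement of $m$ by a positive power of $m$, and summation over all larger values of $m$. In proving one, we may assume that $m$ is large.

### Construction

Let $\mu$ be the $\sigma$-finite law of a two-sided rate-$D_S$ walk whose position at time $0$ is distributed as $\rho$ times counting measure. It is invariant under time shifts, level shifts and time reversal. For a path $w$, we write $w(t)$ for its level.

Take a Poisson process of intensity $\mu$. Each point is a particle, and its path $W$ is called its *free path*. Each particle also carries two independent kinds of clocks.

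* Its *move clocks* are rate-$D_I$ Poisson processes: one for "up", one for "down", and one for each oriented edge of $\Gamma$. Let $Y(t)$ be the number of up rings minus the number of down rings by time $t$.
* Its *reaction clock* is a unit Poisson process on $[0,\infty)^2$. If $\lambda<\infty$, the particle is infected at the first point $(t,u)$ with $u\le\lambda n$, where $n$ is the number of infected particles then at its vertex.

A particle follows its free path until it is infected, and obeys its move clocks afterwards. Its level is $X(t)$, with $X=W$ at negative times. The added particle needs only move clocks, and we set $W\equiv0$ for it. The path and clocks of a particle are its *data*, and $\mathcal F_t$ is generated by all data up to time $t$.

For a stopping time $\tau$ and a particle chosen $\mathcal F_\tau$-measurably, put
$$M_\tau(t)=\sup_{u\le t}|W(\tau+u)-W(\tau)|+2\sup_{u\le t}|Y(\tau+u)-Y(\tau)|.$$
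This bounds the particle's displacement during $[\tau,\tau+t]$, whatever its infection time. The exponential maximal inequality gives
$$\mathbb P\big(M_\tau(t)>m+t^{0.51}\text{ for some }t\ge0\mid\mathcal F_\tau\big)\le\varepsilon(m).\tag{1}$$
The same bound holds for a free path run backwards from a deterministic time.

For fixed $t$, the intervals with centre $W(0)$ and radius $M_0(t)$ form a Poisson Boolean model with finite mean radius. By ergodicity, infinitely many levels in both directions are uncovered, and no particle visits such a level by time $t$. Up to time $t$ the infection therefore involves only finitely many particles. So the process is well defined and $T_x\to\infty$. Each $T_x$ is finite because the added particle is recurrent.

We write $\mathbb P^+$ for the law of the process after deleting the Poisson particles with $W(0)<0$. **The symbol $\Pr$ stands for either $\mathbb P$ or $\mathbb P^+$.**

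### Old and fresh particles

Put
$$\mathcal W_0=\{w:w(0)\ge0\},\qquad \mathcal W_x=\{w:w(s)>R_s\text{ for all }0\le s<T_x\}\quad(x\ge1).$$
A Poisson particle is *$x$-fresh* if its free path lies in $\mathcal W_x$. All other particles are *$x$-old*. An $x$-fresh particle meets no infected particle before $T_x$, and has level at least $x$ at time $T_x$.

The *$x$-leader* is the infected particle that jumps to level $x$ at time $T_x$. The $0$-leader is the added particle. A particle has *stage $y$* if it is $y$-fresh and $(y+1)$-old. Its free path then visits level $y$ during $[T_y,T_{y+1})$.

Let $\mathcal G_x$ be generated by $T_x$ and the data up to $T_x$ of the unlabelled collection of $x$-old particles. Let $\mathcal H_x$ also include all later data of the $x$-old particles other than the leader. Then $\mathcal G_x$ increases with $x$ and is contained in $\mathcal F_{T_x}$. It determines $(R_s)_{s\le T_x}$ and $\mathcal W_x$.

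**Lemma 1.** *Under $\Pr$, given $\mathcal H_x$, the $x$-fresh particles form a Poisson process of intensity $\mu|_{\mathcal W_x}$, with independent clocks. The leader's move clocks after $T_x$ are independent of them and have their original law.*

*Proof.* The case $x=0$ is clear. For $x\ge1$, condition on the particles starting at levels $\le0$. Let $\Pi$ be the Poisson process of the remaining particles with their clocks, and let $\bar\mu$ be its intensity. Only finitely many points of $\Pi$ are $x$-old.

For a finite set $\xi$, let $\mathcal W(\xi)$ be the set $\mathcal W_x$ computed with $\xi$ in place of $\Pi$. Adding particles with paths in $\mathcal W(\xi)$ does not change the infection before $T_x$. Hence $\xi\subset\Pi$ is the set of $x$-old points exactly when $\xi\cap\mathcal W(\xi)=\emptyset$ and $\Pi\setminus\xi\subset\mathcal W(\xi)$. The multivariate Mecke formula [9, Theorem 4.4] gives
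$$\mathbb E[f(\text{old})g(\text{fresh})]=\sum_{k\ge0}\frac1{k!}\int f(\xi)\,\mathbf 1_{\{\xi\cap\mathcal W(\xi)=\emptyset\}}\,\mathbb E\big[g(\Pi);\,\Pi\subset\mathcal W(\xi)\big]\,\bar\mu^{k}(d\xi).$$
The inner expectation equals $\mathbb P(\Pi\subset\mathcal W(\xi))\,\mathbb E\,g(\Pi\cap\mathcal W(\xi))$. This proves the first claim conditionally on all data of the old particles. The second follows from the strong Markov property at $T_x$. ∎

### Trials

**Lemma 2.** *Suppose that at a stopping time $\tau$ an infected particle and a susceptible particle, the target, are within $d\ge1$ levels of each other. Then there is an event of conditional probability at least $c$ given $\mathcal F_\tau$ on which the target is infected by time $\tau+d^2+1$. This event is determined by $\mathcal F_\tau$ and the data of the two particles during $[\tau,\tau+d^2+1]$.*

*Proof.* The level difference between the infected particle and the target's free path is a symmetric nearest-neighbour walk. It hits $0$ within time $d^2$ with probability at least $c$. In the next unit of time, with probability at least $c$, the free path stays put, the infected particle walks to it within that copy of $\Gamma$, and the reaction clock then has a point with $u\le\lambda$. ∎

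We call this experiment a *trial of range $d$*. We will use the following observation.

**Independence principle.** Suppose experiments start at stopping times $\tau_1\le\tau_2\le\cdots$. Suppose the $i$th depends only on $\mathcal F_{\tau_i}$ and on the subsequent data of particles chosen at $\tau_i$, and succeeds with conditional probability at least $p$. If no particle takes part in two experiments at once, the successes dominate i.i.d. Bernoulli($p$) variables.

Indeed, given $\mathcal F_{\tau_i}$, the earlier outcomes depend only on the future data of other particles. An experiment that is not performed counts as a success.

## 3. The largest slow scale

Let
$$h(m)=\frac{m^2}{\sqrt{\log(e+m)}}.$$
This function is increasing, and $h(am)\le a^2h(m)$ for $a\ge1$. Call a level $z\ge0$ *$j$-clear* if
$$T_z-T_{z-i}\le j^2+4h(i)\qquad\text{for all }0\le i\le z.$$
This event belongs to $\mathcal G_z$. Level $0$ is always $j$-clear.

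**Lemma 3.** *Let $I$ be the number of infections that take place at levels in $(z,z+3j)$ by time $T_{z+3j}+j$. On the event that $z$ is $j$-clear,*
$$\Pr\big(T_{z+3j}-T_z\le j^2,\ I<j^{1/20}\mid\mathcal G_z\big)\le\varepsilon(j).$$

*Proof.* Measure times from $T_z$ and levels from $z$. Let $g(s)=h^{-1}(s/8)$, so that $g(s)\ge c\,s^{1/2}(\log s)^{1/4}$ for large $s$. Call a path *marked* if
$$0<w(t)<3j\ \text{ for }|t|\le2j^2,\qquad w(-s)>-g(s)\ \text{ for }s\ge2j^2.$$
If the running maximum at time $-s$ equals $-i$, clearness gives $s\le j^2+4h(i)$. For $s\ge2j^2$ this forces $i\ge g(s)$. Hence all marked paths belong to $\mathcal W_z$.

For every integer $t\in[0,j^2]$ and every level in $[j,2j]$, the marked paths that stay at that level throughout $[t,t+1]$ have $\mu$-measure at least $c$. To see this, run the path forwards and backwards from time $t$. It stays put for one unit of time and satisfies the first condition with probability at least $c$, by Donsker's theorem. It violates the second condition with probability tending to $0$ as $j\to\infty$, by the law of the iterated logarithm.

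Put $d=\lceil j^{1/10}\rceil$, and $y_i=j+i\lceil j^{1/2}\rceil$ for $1\le i\le j^{1/2}/4$. By Lemma 1, outside conditional probability $\varepsilon(j)$:

(a) At every time in $[0,j^2]$, every interval $[y_i,y_i+d]$ contains the free paths of more than $j^{1/20}$ marked particles.

When the front first reaches $y_i$, choose a susceptible particle within $d$ levels of the leader and start a trial of range $d$ between them. Declare the trial *void* if there is no such particle, or if the leader or the chosen particle is still engaged in an earlier trial. By (1) and the independence principle, outside conditional probability $\varepsilon(j)$:

(b) No participant moves $j^{1/2}/2$ or more levels during its trial.

(c) At least $cj^{1/2}$ trials are void or successful.

Assume (a), (b), (c), that level $3j$ is reached by time $j^2$, and that $I<j^{1/20}$. A marked particle infected by the time the front reaches $y_i$ is counted in $I$. So by (a) a susceptible target always exists. By (b), a particle engaged in an earlier trial is not within $d$ levels of $y_i$. Thus no trial is void.

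The successful trials infect distinct particles, all counted in $I$. So (c) gives $I\ge cj^{1/2}$, a contradiction. ∎

**Lemma 4.** *Let $m^{1/2}\le j\le m/3$. On the event that $z$ is $j$-clear,*
$$\Pr\big(T_{z+3j}-T_z\le j^2,\ T_{z+2m}-T_{z+3j}>h(m)/8\mid\mathcal G_z\big)\le\varepsilon(m).$$

*Proof.* An infected particle gains $2m$ levels in time $h(m)/16$ with probability at least
$$\exp(-C\sqrt{\log m}).\tag{2}$$
To see this, cut the time into $q=\lceil\sqrt{\log m}\,\rceil$ equal pieces. Each has length of order $(m/q)^2$, so the particle gains $2m/q$ levels in it with probability at least $c$.

Apply the independence principle to the first $\lceil j^{1/20}\rceil$ particles infected at levels in $(z,z+3j)$. By Lemma 3 we may assume that they are all infected by time $T_{z+3j}+j$. The probability that none achieves the gain in (2) is at most
$$\exp\big(-m^{1/40}e^{-C\sqrt{\log m}}\big)\le\varepsilon(m).$$
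If one does, then $T_{z+2m}-T_{z+3j}\le j+h(m)/16\le h(m)/8$. ∎

Define the *largest slow scale* at $x$ by
$$\ell_x=\max\{0\le m\le x:\ T_x-T_{x-m}\ge h(m)\}.$$

**Proposition 5.**

*(a) If $2m\le x$, then $\Pr(\ell_x=m\mid\mathcal G_{x-2m})\le\varepsilon(m)$.*

*(b) $\mathbb P(T_x\ge h(x)/4)\le\varepsilon(x)$, and $\mathbb P(\ell_x\ge m)\le\varepsilon(m)$ uniformly in $x$.*

*(c) $\mathbb P^+$-almost surely, for every $\eta>0$, we have $\ell_x<x^\eta$ for all large $x$.*

*Proof.* (a) Put $j=\lceil4\sqrt{h(m)}\,\rceil$ and $z=x-m-3j$. For large $m$ we have $m^{1/2}\le j\le m/3$, so $z\ge x-2m$. If $\ell_x=m$, maximality gives, for $0\le i\le z$,
$$T_x-T_{z-i}<h(m+3j+i)\le h(4m)+h(2i)\le j^2+4h(i).$$
Thus $z$ is $j$-clear and $T_{z+3j}-T_z\le j^2$. On the other hand,
$$T_{z+2m}-T_{z+3j}\ge T_x-T_{x-m}\ge h(m).$$
Lemma 4 applies, and $\mathcal G_{x-2m}\subset\mathcal G_z$.

(b) Put $d=\lceil x^{1/10}\rceil$, and mark the free paths that stay in $(-x,x)$ during $[0,2x^{1/2}]$. At each multiple of $d^2+1$ up to $x^{1/2}$, start a trial between the added particle and a susceptible particle within $d$ levels of it. Declare the trial void if there is none. Outside probability $\varepsilon(x)$:

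* The added particle stays in $[-x/4,x/4]$ until time $2x^{1/2}$, and no target moves $x/2$ levels during its trial.
* At each trial time, every interval of $d$ levels in $[-x/2,x/2]$ contains more than $x^{1/20}$ marked free paths.
* At least $cx^{3/10}$ trials are void or successful.

As in Lemma 3, at least $x^{1/20}$ infections then take place in $(-x,x)$ by time $2x^{1/2}$. By (2), outside probability $\varepsilon(x)$, it follows that $T_x\le2x^{1/2}+h(x)/16<h(x)/4$.

Now $\ell_x>x/2$ implies $T_x\ge h(x/2)\ge h(x)/4$. Together with (a) and $\ell_x\le x$, this gives the second bound.

(c) Let $j(m)=\lfloor\sqrt{h(m)}/3\rfloor$ and $A_m=\{T_{3j(m)}\le j(m)^2\}$. By Lemma 4 with $z=0$ and Borel–Cantelli, almost surely for all large $m$, the event $A_m$ implies
$$T_{2m}\le h(m)/9+h(m)/8<h(m)/4.$$
For large $m$ this in turn implies $A_{m'}$ for all $m'\in[2m,4m]$, because $3j(m')\le2m$ and $j(m')^2\ge h(m)/4$.

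The added particle satisfies $\limsup Y(t)/\sqrt t=\infty$, and every large integer is of the form $j(m)$. So $A_m$ occurs infinitely often, and hence for all large $m$. It follows that $T_x<h(x)/4$, and therefore $\ell_x\le x/2$, for all large $x$. Now apply (a) and Borel–Cantelli. ∎

## 4. The size of a stage

Let $Z_y$ be the least integer $m\ge1$ such that all of the following hold.

* **(Z1)** $T_{y+1}-T_y\le m$, and $r_t\ge y-m$ for $t\in[T_y,T_{y+1})$.
* **(Z2)** There are at most $m$ particles of stage $y$, and each satisfies $|X(t)-y|\le m+|t-T_y|^{3/5}$ for all $t\in\mathbb R$.
* **(Z3)** Each particle of stage $y$ is infected by time $T_y+m$.

Repeated trials with the added particle show that every particle is eventually infected. So every $0$-fresh particle has a finite stage, and every $Z_y$ is finite, under both $\mathbb P$ and $\mathbb P^+$.

**Proposition 6.**

*(a) $\mathbb P(Z_y>m)\le\varepsilon(m)$ uniformly in $y\ge0$.*

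*(b) If $m\le n\le y/3$, then $\mathbb P\big(Z_y>m,\ \max_{z\le2y}\ell_z\le n\mid\mathcal G_{y-3n}\big)\le\varepsilon(m)$.*

*(c) $\mathbb P^+$-almost surely, $Z_y\le y^{1/20}$ for all large $y$.*

*Proof.* Put $k=\lceil m^{1/100}\rceil$. For $m\le y/2$, let $F_{y,m}$ be the event that $\ell_z<k$ whenever $|z-y|\le m$. We will prove
$$\Pr(F_{y,m},\ Z_y>m^2\mid\mathcal G_{y-m})\le\varepsilon(m).\tag{3}$$
In Steps 1–3 we work on $F_{y,m}$ and discard events of conditional probability $\varepsilon(m)$.

*Step 1: infections occur everywhere near $y$.* For $|z-y|\le m$ we have $T_z-T_{z-1}\le k^2$, and $T_z-T_{z-i}\le k^2+h(i)$ for all $i\le z$. Take $j=3k^2$. Each $z\in[y-m,y+m-3j]$ is then $j$-clear and satisfies $T_{z+3j}-T_z\le j^2$. By Lemma 3 we may assume:

> **(A)** $T_{y+1}-T_y\le k^2$. In every interval of $\lfloor m^{1/10}\rfloor$ levels inside $[y-m,y+m]$, the first infection takes place within time $m^{1.1}$ of $T_y$.

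*Step 2: (Z1) and (Z2).* Property (Z1) follows from (A) and from (1) applied to the $y$-leader.

Consider the $y$-fresh particles whose free paths visit level $y$ during $[T_y,T_y+k^2]$. They include all particles of stage $y$. Given $\mathcal G_y$, they form a Poisson process of total mass at most $Ck^2$. By (1), the expected number of them that violate one of
$$|W(T_y)-y|\le \tfrac m8,\qquad M_{T_y}(t)\le \tfrac m8+t^{3/5},\qquad |W(T_y-t)-W(T_y)|\le \tfrac m8+t^{3/5}$$
for some $t\ge0$ is at most $\varepsilon(m)$. So we may assume that there are at most $m$ particles of stage $y$, and that each satisfies
$$|X(t)-y|\le m/4+|t-T_y|^{3/5}\qquad(t\in\mathbb R).\tag{4}$$

*Step 3: (Z3).* Let $S=T_y+m^{1.1}$. Cut $[y-m,y+m]$ into intervals of $\lfloor m^{1/10}\rfloor$ levels, ignoring a remainder, and take the first particle infected in each. By (1), we may assume that none of these moves $m^{0.58}$ levels in the $2m^{1.1}$ time units after its infection. By (A), the following $\mathcal F_S$-measurable event then holds: every interval of $\lceil m^{0.6}\rceil$ levels in $[y-m,y+m]$ contains at least $m^{1/2}/2$ infected particles at time $S$.

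Condition on $\mathcal F_S$ and assume this event. Put $d=\lceil m^{1/5}\rceil$. The *test times* are the times $S+u$, where $u\in[m^{1.2},2m^{1.2}]$ is a multiple of $d^2+1$. There are at least $cm^{0.8}$ of them.

Fix a test time and a level $i\in[y-m,y+m]$. At time $S$, at least $m^{1/2}/2$ infected particles are within $\lceil m^{0.6}\rceil$ levels of $i$. By the local central limit theorem, each is within $d$ levels of $i$ at the test time with probability at least $cm^{-0.4}$, independently of the others. The probability that none is there is at most $\exp(-cm^{0.1})$. So we may assume that at every test time, every level in $[y-m,y+m]$ has an infected particle within distance $d$.

By (4), each particle of stage $y$ lies in $[y-m,y+m]$ at all test times. By Lemma 2, the probability that a given one is susceptible and within $d$ levels of an infected particle at every test time is at most $\exp(-cm^{0.8})$. So we may assume that all are infected by time $T_y+3m^{1.2}$. This proves (3).

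*Step 4: conclusion.* For $m\le y/2$, (3) and Proposition 5(b) give $\mathbb P(Z_y>m^2)\le\varepsilon(m)$.

For $m>y/2$ we use the reflection symmetry of $\mathbb P$. By Proposition 5(b), outside probability $\varepsilon(m)$ we have $T_k\le k^2$ and $\ell_z<k$ for all $z\le3m$, both for the process and for its mirror image. Every interval in (A) contains an interval $(z,z+3j)$ with $k\le z\le3m-3j$, or the mirror image of one. So Lemma 3 again gives (A), with all the times involved lying in $[0,m^{1.1}]$. Steps 2 and 3 used only (A). This proves (a).

For (b), apply (3) with $m'=\lfloor\sqrt m\rfloor$. If $F_{y,m'}$ fails while $\max_{z\le2y}\ell_z\le n$, then $\ell_z=i$ for some $|z-y|\le m'$ and some $i\in[(m')^{1/100},n]$. Since $z-2i\ge y-3n$, Proposition 5(a) bounds the conditional probability of this by $\varepsilon(m)$.

For (c), take $m=\lfloor y^{1/40}\rfloor$. By Proposition 5(c), $F_{y,m}$ holds for all large $y$. Apply (3) and Borel–Cantelli. ∎

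## 5. Cuts

Let $\varphi(t)=t^{2/3}$, which is subadditive. Put
$$\mathcal C=\{w\in\mathcal W_0:\ w(-s)>-\varphi(s)\text{ for all }s>0\}.$$
By (1), $\mu(\mathcal W_0\setminus\mathcal C)<\infty$. So under $\mathbb P^+$, the event $B$ that all Poisson particles have free paths in $\mathcal C$ has some probability $p_0>0$.

Let $E_K$ be the event that:

* $r_t>2\varphi(t)-K$ for all $t\ge0$; and
* every Poisson particle satisfies $X(t)>2\varphi(t)-K$ at all times $t\ge0$ up to and including its infection time.

We claim that $\mathbb P^+(\bigcup_KE_K)=1$. Indeed, Proposition 6(c) gives $y-2Z_y-2\varphi(T_y+Z_y)\to\infty$. During $[T_y,T_{y+1})$ the front is at least $y-Z_y$. A particle of stage $y$ is above the front before $T_y$. From $T_y$ until its infection, which occurs by $T_y+Z_y$, its level is at least $y-2Z_y$. The claim follows.

Fix $K\ge1$ such that $q:=\mathbb P^+(E_K\mid B)>0$, and put
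$$\mathbb Q=\mathbb P^+(\,\cdot\mid B\cap E_K).$$

Let $\theta_x$ be the system consisting only of the $x$-leader and the $x$-fresh particles, started at time $T_x$. Its levels are measured from $x$ and its times from $T_x$. If the leader arrives at $(x,o)$, this is a system of the same kind as under $\mathbb P^+$.

**Definition.** A level $x\ge1$ is a *cut* if the following hold, with $T=T_x$.

* **(C1)** The leader arrives at $(x,o)$. For $0\le s\le T$ we have $R_{T-s}\le x-2\varphi(s)$. All particles of stages less than $x$ are infected before $T$.
* **(C2)** Every $x$-old particle other than the leader satisfies $X(T+t)\le x-K+\varphi(t)$ for all $t\ge0$. If it is still susceptible at $T$, this is required for every possible infection time in $[T,\infty]$.
* **(C3)** $\theta_x\in B$.
* **(C4)** $\theta_x\in E_K$.

Conditions (C1) and (C2) are $\mathcal H_x$-measurable. We also need the version of (C4) for the full process.

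* **(C4′)** For all $t\ge0$, $r_{T+t}>x-K+2\varphi(t)$. Each $x$-fresh particle lies above this curve from time $T$ up to and including its infection time.

**Lemma 7.** *Given (C1) and (C2), conditions (C4) and (C4′) are equivalent. When they hold, the leader and the $x$-fresh particles evolve exactly as in $\theta_x$, and the front is that of $\theta_x$. Moreover, there is an $\mathcal H_x$-measurable $p_x\in[p_0,1]$ such that, for every event $A$,*
$$\mathbb P(x\text{ is a cut},\ \theta_x\in A\mid\mathcal H_x)=\mathbf 1_{\{\text{(C1), (C2)}\}}\;p_x\,q\,\mathbb Q(A).\tag{5}$$

*Proof.* The two evolutions agree until the first time that some $x$-fresh particle is infected in one but not the other. At that time the particle must share a vertex with an $x$-old particle other than the leader. By (C2) it is then not above the curve in (C4′), although it has not been infected earlier in either system. Each of (C4) and (C4′) excludes this. By (C2), no old particle other than the leader can lie above that curve either. This proves the first two statements.

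On (C1), the recentred set $\mathcal W_x$ lies between $\mathcal C$ and $\mathcal W_0$, up to a $\mu$-null set. By Lemma 1, (C3) therefore has conditional probability $p_x\ge p_0$. Given (C3) as well, $\theta_x$ has law $\mathbb P^+(\cdot\mid B)$. This gives (5). ∎

**Lemma 8.** *On the event that $x$ is a cut:*

*(a) a level $y>x$ is a cut if and only if $y-x$ is a cut of $\theta_x$;*

*(b) the set of cuts less than $x$ coincides with an $\mathcal H_x$-measurable set.*

*Proof.* Suppose $x_1<x_2$ and $x_2-x_1\ge2\varphi(T_{x_2}-T_{x_1})$, as is the case when (C1) holds at $x_2$. For $\alpha\in\{1,2\}$, subadditivity gives
$$\begin{aligned}x_1+\alpha\varphi(t-T_{x_1})&\le x_2+\alpha\varphi(t-T_{x_2})&&(t\ge T_{x_2}),\\ x_1-\alpha\varphi(T_{x_1}-t)&\le x_2-\alpha\varphi(T_{x_2}-t)&&(t\le T_{x_1}).\end{aligned}\tag{6}$$

(a) By Lemma 7, the conditions for $y$ to be a cut are those for $y-x$ to be a cut of $\theta_x$, together with three more:

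* the bound on $R$ before $T_x$;
* the infection of the particles of stages less than $x$;
* (C2) for the $x$-old particles other than the $x$-leader.

If $y-x$ is a cut of $\theta_x$, then (6) applies to $x<y$. The three extra conditions then follow from (C1) and (C2) at $x$.

(b) Let $x'<x$, so that (6) applies to $x'<x$. We check the four conditions at $x'$, using (C4′) in place of (C4).

Condition (C1) is $\mathcal G_{x'}$-measurable.

If the $x$-leader is an $x'$-old particle other than the $x'$-leader, then (C2) at $x'$ fails at time $T_x$. Otherwise (C2) at $x'$ involves only data in $\mathcal H_x$.

Condition (C3) at $x'$ holds for the $x$-fresh particles by (6). For the other $x'$-fresh particles it involves only data in $\mathcal G_x$.

Condition (C4′) at $x'$ holds from time $T_x$ on. This follows from (6) and (C4′) at $x$, since the particles of stages less than $x$ are already infected. Before $T_x$ the $x$-fresh particles are above the front, so the remaining part of (C4′) is determined by $\mathcal G_x$. ∎

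## 6. Cuts are frequent

**Proposition 9.** $\mathbb P(\text{there is no cut in }[N,2N])\le\varepsilon(N)$.

*Proof.* Let $N$ be large and put $n=\lfloor N^{1/2}\rfloor$. We show that a cut has a chance bounded below given the past a distance of order $n$ behind it. We then show that it can almost be recognized $n$ levels later.

Let $\Lambda$ be the event that, for every $i\ge0$, at most $N+i$ of the $0$-old particles start at level $-i$, and each of these satisfies
$$M_0(t)\le N/4+i/2+t^{3/5}\qquad(t\ge0).$$
By (1), $\mathbb P(\Lambda^c)\le\varepsilon(N)$.

**Step 1: tame levels.** For $x\in[N,3N]$ and an integer $a\le n$, call $x$ *$a$-tame* if $\Lambda$ holds and
$$Z_{x-k}\le(a+k)^{1/20}\qquad(1\le k\le x),\tag{7}$$
$$T_x-T_{x-k}>k^{1/2}\qquad(a\le k\le x/2).\tag{8}$$
We claim that
$$\mathbb P(x\text{ is not }a\text{-tame}\mid\mathcal G_{x-4n})\le\varepsilon(a)+\Delta,\qquad\text{where }\Delta\ge0,\ \ \mathbb E\Delta\le\varepsilon(N).\tag{9}$$

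Let $V_k$ be the event that $T_x-T_{x-k}\le k^{1/2}$ and that, throughout $[T_{x-k},T_x)$, at most $k^{1/4}$ infected particles are at level $R_t$. The process $R$ jumps at rate $D_I$ times the number of such particles. Hence
$$\mathbb P(V_k\mid\mathcal F_{T_{x-k}})\le\mathbb P\big(\mathrm{Poisson}(D_Ik^{3/4})\ge k\big)\le\varepsilon(k).$$

Assume $\Lambda$ and (7). Then $T_x\le(4N)^{1.05}$, so
$$\text{a $0$-old particle started at level $-i$ stays below $N/2-i/2$ until time $T_x$.}\tag{10}$$
Let $a\le k\le x/2$ and $y\in[x-k,x)$. If a particle of stage $y-i$ is at level $y$ during $[T_y,T_{y+1})$, then (Z1) and (Z2) give
$$i\le\beta+((i+1)\beta)^{3/5},\qquad\text{where }\beta=(2k+i)^{1/20}.$$
This forces $i\le Ck^{1/8}$. By (10), the number of infected particles at level $y$ is therefore at most $Ck^{1/8+1/20}$, which is less than $k^{1/4}$ when $a$ is large. So a failure of (8) at $k$ implies $V_k$.

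Thus if $x$ is not $a$-tame, then $\Lambda$ fails, or (7) fails for some $k$, or $V_k$ occurs for some $k\ge a$. The events with $k>n$, together with $\Lambda^c$ and $\{\max_{z\le6N}\ell_z>n\}$, have total probability at most $\varepsilon(N)$. Let $\Delta$ be the conditional probability of their union. By Proposition 6(b) and the bound on $V_k$, what remains has conditional probability at most
$$\sum_{k\ge1}\varepsilon(a+k)+\sum_{k\ge a}\varepsilon(k)\le\varepsilon(a).$$
This proves (9).

**Step 2: creating a cut.** Fix a constant $a$ for which $\varepsilon(a)\le1/4$ in (9). Call $x$ *good* if the following $\mathcal G_x$-measurable conditions hold, where $L$ is a large constant.

* **(G1)** $T_x-T_{x-i}\le(L+i)^{1.05}$ for $0\le i\le x$.
* **(G2)** For each $i\ge0$, at most $(L+i)^3$ of the $x$-old particles have level $\ge x-i$ at time $T_x$.
* **(G3)** Every particle of stage less than $x$ that is susceptible at $T_x$ then has level $\ge x-L$.

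We can choose $L$, independently of $N$, so that every $a$-tame level is good. Indeed, (G1) follows from (7). At time $T_x$, a particle of stage $x-k$ is within
$$(a+k)^{1/20}+(a+k)^{0.63}\le k/2+C$$
levels of $x-k$. So the particles that have a stage contribute at most $(C+2i)^{1.05}$ to the count in (G2). By (10) and $\Lambda$, the $0$-old particles contribute only when $i>N/2$, and then at most $12i^2$. Finally, (8) gives $T_x-T_{x-k}>\lfloor k/2\rfloor^{1/2}>Z_{x-k}$ for $C\le k\le x$. So only particles of the last $C$ stages can violate (G3), and these are within a bounded distance of $x$.

By (9) and Markov's inequality, outside an event of probability $\varepsilon(N)$,
$$\mathbb P(x\text{ is good}\mid\mathcal G_{x-4n})\ge1/2.\tag{11}$$

Now condition on $\mathcal G_x$ and suppose that $x$ is good. Choose a large constant $J$, and then an integer $b>J+K+1$ such that
$$2\varphi\big(1+(L+i)^{1.05}\big)\le b+i\qquad\text{for all }i\ge0.$$
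Call an $x$-old particle other than the leader *near* if its level at $T_x$ is at least $x-L$. There are at most $8L^3$ near particles. Let $U=[T_x,T_x+1/3]$, and consider three events.

* **(E1)** No free path of an $x$-fresh particle visits a level $\le x+b$ during $U$.
* **(E2)** The free paths and move clocks of the near particles have no jumps during $U$. Every $x$-old particle other than the leader, at level $x-i$ say, satisfies $M_{T_x}(t)\le i+J+\varphi(t)$ for all $t\ge0$.
* **(E3)** During $U$, the leader tours all vertices with levels in $[x-L,x]$ without leaving these levels, goes to $(x,o)$, and then goes straight up to $(x+b,o)$. The reaction clock of each near particle has a point with $u\le\lambda$ while the leader is at the vertex that particle occupied at $T_x$.

These events involve disjoint data, so they are conditionally independent by Lemma 1 and the strong Markov property. Each has conditional probability bounded below by a positive constant. This is clear for (E1) and (E3). For (E2), condition on its first requirement. By (1) and (G2), the second then fails with probability at most $\sum_i(L+i)^3\varepsilon(J+i)$, which is at most $1/2$ for large $J$.

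Suppose all three events occur. Then the $x$-leader is also the $(x+b)$-leader, and $T':=T_{x+b}\le T_x+1/3$. No particle has stage in $[x,x+b)$. By (G3), all particles of earlier stages are infected before $T'$.

For $0<s\le1/3$, we have $R_{T'-s}\le x+b-1\le x+b-2\varphi(s)$. For $s>1/3$, write $R_{T'-s}=x-i$. By (G1), $s\le1+(L+i)^{1.05}$, so again $R_{T'-s}\le x+b-2\varphi(s)$. Thus (C1) holds at $x+b$. Condition (C2) at $x+b$ follows from (E2) and $b>J+K+1$.

By (5) and (11), there is a constant $p>0$ such that, outside an event of probability $\varepsilon(N)$,
$$\mathbb P(x+b\text{ is a cut}\mid\mathcal G_{x-4n})\ge p.\tag{12}$$

**Step 3: recognizing a cut.** For $x\in[N,2N]$, let $\widehat C_x$ be the event that:

* (C1) holds at $x$;
* (C2) and (C4′) hold at all times before $T_{x+n}$; and
* (C3) holds for the particles of stages in $[x,x+n)$.

This event belongs to $\mathcal G_{x+n}$ and contains the event that $x$ is a cut. We claim that
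$$\mathbb P(\widehat C_x,\ x\text{ is not a cut})\le\varepsilon(N).\tag{13}$$
By (9) and Proposition 6(a), we may assume that $x+n$ is $\lfloor n/2\rfloor$-tame and that $Z_y\le(N+y)^{1/100}$ for all $y\ge0$. Assume also $\widehat C_x$. We check the remaining requirements.

*Condition (C2).* Let $T_x+t\ge T_{x+n}$, so that $t>n^{1/2}$ by (8). Put $\beta=(3N)^{1/100}$. A particle of stage $x-k$ is infected before $T_x$ by (C1). Its level at time $T_x+t$ is at most
$$x-k+\beta+(k\beta+t)^{3/5}\le x+C\beta^{3/2}+t^{3/5}\le x-K+\varphi(t).$$
By $\Lambda$, a $0$-old particle has level at most $N/4+(2N\beta+t)^{3/5}\le x-K+\varphi(t)$, whatever its infection time.

*Condition (C4′).* Let $y=x+k$ with $k\ge n/2$. Then $N+y\le Ck^2$, so $Z_{y'}\le k^{1/20}$ for all $y'\le y$. Hence
$$T_y+Z_y-T_x\le k^{1.1},\qquad y-2Z_y>x+2\varphi(k^{1.1}).$$
This gives (C4′) for the front from time $T_{x+n}$ on. It also gives (C4′) for the particles of stage $y$ from time $T_y$ on, and before $T_y$ they are above the front. By (8), the particles of stages in $[x,x+n/2)$ are infected before $T_{x+n}$.

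*Condition (C3).* For a particle of stage $x+k$ with $k\ge n$, and for $s>0$,
$$W(T_x-s)\ge x+k-k^{1/20}-(k^{1.1}+s)^{3/5}>x-\varphi(s).$$
This proves (13).

**Step 4: conclusion.** For $0\le i<n/12$, put $x_i=N+6ni$ and $\mathcal A_i=\mathcal G_{x_i-4n}$. The event $\widehat C_{x_i+b}$ belongs to $\mathcal A_{i+1}$. By (12), the $\mathcal A_i$-measurable event
$$B_i=\{\mathbb P(\widehat C_{x_i+b}\mid\mathcal A_i)\ge p\}$$
has probability at least $1-\varepsilon(N)$. Successive conditioning gives
$$\mathbb P\Big(\bigcap_i\big(B_i\setminus\widehat C_{x_i+b}\big)\Big)\le(1-p)^{n/12}.$$
So outside probability $\varepsilon(N)$ some $\widehat C_{x_i+b}$ occurs, and by (13) the corresponding level is a cut. ∎

## 7. Proof of the theorem

**Renewal structure.** By Proposition 9 there are infinitely many cuts $\kappa_1<\kappa_2<\cdots$, and $\mathbb P(\kappa_2>m)\le\varepsilon(m)$. Since $T_x\le\sum_{y<x}Z_y$, Proposition 6(a) gives
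$$\mathbb P(T_{\kappa_2}>m^2)\le\mathbb P(\kappa_2>m)+m\,\varepsilon(m)\le\varepsilon(m).$$

Put $\xi_k=\kappa_{k+1}-\kappa_k$ and $\tau_k=T_{\kappa_{k+1}}-T_{\kappa_k}$. The *$k$th block* consists of $(\xi_k,\tau_k)$ and the positions and types, in coordinates centred at $(\kappa_k,T_{\kappa_k})$, of:

* the $\kappa_k$-leader from time $T_{\kappa_k}$ on; and
* the particles of stages in $[\kappa_k,\kappa_{k+1})$, at all times.

One of these particles becomes the $\kappa_{k+1}$-leader. Its trajectory from $T_{\kappa_{k+1}}$ on is assigned to the next block instead.

By Lemmas 7 and 8(a), the $k$th block is a fixed function of $\theta_{\kappa_k}$. On $\{\kappa_k=x\}$, the earlier blocks are determined by $\mathcal H_x$. This follows from Lemma 8(b) and the fact that their particles are infected before $T_x$, and so afterwards obey only their own move clocks.

Let $F$ be a bounded function of $(\kappa_1,T_{\kappa_1})$ and the first $k-1$ blocks. Then
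$$F\,\mathbf 1_{\{\kappa_k=x\}}=F_x\,\mathbf 1_{\{x\text{ is a cut}\}}$$
for some $\mathcal H_x$-measurable $F_x$. Applying (5) and summing over $x$ gives
$$\mathbb E[F;\ \theta_{\kappa_k}\in A]=\mathbb E[F]\,\mathbb Q(A).$$
So the blocks are i.i.d. and independent of $(\kappa_1,T_{\kappa_1})$. This proves part 4.

**Shape theorem.** Define
$$v=\frac{\mathbb E\xi_1}{\mathbb E\tau_1}\in(0,\infty),\qquad\sigma^2=\frac{\mathbb E(\xi_1-v\tau_1)^2}{\mathbb E\tau_1}<\infty.$$
For $T_{\kappa_k}\le t<T_{\kappa_{k+1}}$, condition (C4′) gives
$$\kappa_k-K\le r_t\le\kappa_{k+1}.\tag{14}$$
The strong law of large numbers yields $r_t/t\to v$. At such a time $t$, by (C1) and (C4′), every susceptible particle that started at a level $\ge0$ has level at least $\kappa_k-K$. Reflection gives the corresponding statements for the lower front and for particles that started at levels $\le0$. This proves part 1.

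**Central limit theorem.** By (14), for $T_{\kappa_k}\le t<T_{\kappa_{k+1}}$,
$$\Big|r_t-vt-\sum_{i<k}(\xi_i-v\tau_i)\Big|\le K+\kappa_1+vT_{\kappa_1}+\xi_k+v\tau_k.$$
The summands are i.i.d., centred and square integrable. Also $n^{-1/2}\max_{k\le Cn}(\xi_k+v\tau_k)\to0$ in probability, and $k/t\to1/\mathbb E\tau_1$ almost surely. Donsker's theorem and a time change give convergence to Brownian motion with variance $\sigma^2$.

It remains to show that $\sigma>0$. Let $A\subset(0,\infty)$ be a Lebesgue null set. By the strong Markov property, almost surely no move clock rings in $T_x+A$. So $\mathbb P(T_y-T_x\in A)=0$ for all $x<y$. A countable union shows that the law of $\tau_1$ is absolutely continuous. Since $\xi_1$ is an integer, $\xi_1-v\tau_1\ne0$ almost surely. This proves part 2.

**Equilibrium at the front.** For $t\in[T_{\kappa_k},T_{\kappa_{k+1}})$, let $\Xi_t$ consist of the age $t-T_{\kappa_k}$ and the sequence of blocks $k,k+1,\ldots$. This is a delayed regenerative process. Its cycle length is absolutely continuous and has finite mean. The law of such a process at time $t$ converges in total variation as $t\to\infty$ [1, Section VI.1].

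Fix $m$ and choose $u$ with $\varphi(u)>m$. If $x$ is a cut and $T_x\le t-u$, then by (C2) and (C4′) all $x$-old particles other than the leader are below $r_t-m$ at time $t$. So on $\{T_{\kappa_1}\le t-u\}$, the restriction of $\zeta_t$ to the levels $\ge-m$ is a fixed function of $\Xi_{t-u}$. Its law therefore converges in total variation. The limits are consistent in $m$ and define $\nu$. This proves part 3. ∎
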